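# Stable and semistable reduction for surfaces in positive and mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the semistable reduction theorem for smooth projective surfaces in residue characteristic $p>5$, and the stable reduction theorem for log canonical surface pairs in every residue characteristic. As a consequence, the moduli stack of stable surfaces is proper over $\mathbb Z[1/30]$. The main step shows that certain norms on pluricanonical forms, built from normalized discrepancies, become constant in the tower of all finite base changes.

## 1. Introduction

Let $R$ be a complete discrete valuation ring with uniformizer $\pi$ and perfect residue field $k$ of characteristic $p>0$. Its fraction field $K$ may have characteristic $0$ or $p$. For a finite extension $L/K$, a *model* of a projective $K$-variety $X$ over $O_L$ is a normal, flat, projective $O_L$-scheme with generic fibre $X_L$. We follow [Kol13] for singularities of pairs. Canonical divisors of models are relative to the base.

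**Theorem A (semistable reduction).** *Suppose $p>5$. Let $X$ be a smooth, projective, geometrically connected surface over $K$. Over some finite extension of $K$, it has a regular model whose special fibre is a reduced simple normal crossing divisor.*

**Theorem B (stable reduction).** *Let $k$ be algebraically closed, with $p$ arbitrary. Let $(X,\Delta)$ be a projective, geometrically integral, geometrically log canonical surface pair over $K$, with $\Delta$ a $\mathbb Q$-divisor and $K_X+\Delta$ ample. Over some finite extension of $K$, there is a model $\mathcal X$ such that $(\mathcal X,\Delta_{\mathcal X}+\mathcal X_k)$ is log canonical and $K_{\mathcal X}+\Delta_{\mathcal X}$ is ample. These properties persist under every further finite base change.*

Here $\Delta_{\mathcal X}$ is the closure of $\Delta$, and $\mathcal X_k$ is the scheme-theoretic special fibre, which is therefore reduced. We do not claim that the extensions of $K$ are separable.

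**Corollary C.** *The moduli stack $\overline{\mathcal M}_{2,v}$ of stable surfaces of volume $v$ is proper over $\mathbb Z[1/30]$.*

**Corollary D.** *Suppose $p>5$. Let $X/K$ be a K3 surface such that $H^2(X_{\bar K},\mathbb Q_\ell)$ is unramified for some $\ell\ne p$. Then $X$ has good reduction, as an algebraic space, over a finite extension of $K$. If $\operatorname{char}K=0$, the extension can be taken unramified.*

### Previous results

Semistable reduction is classical for curves [DM69] and in residue characteristic zero [KKMS]. De Jong [dJ96] proved it in general after replacing $X$ by an alteration. For surfaces, Saito's theorem on families of curves [Sai04] applies when $p$ is large relative to a pencil on $X$. For example, Matsumoto [Mat15] treats K3 surfaces with a polarization $H$ and $p>H^2+4$.

Hacon and Kovács [HK19, Theorem 4] proved stable reduction in equal characteristic when $p$ exceeds a bound depending on the volume and the coefficients; see also [Chu24]. Such a bound makes the required base change tame. Arvidsson, Bernasconi and Patakfalvi [ABP24], building on [Pos24], proved Corollary C conditionally on locally stable reduction. Corollary D was known in this generality conditionally on semistable reduction [Mat15, LM18, TY23].

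Our hypotheses on $p$ do not depend on the surface, so we must control wild base change.

### Method

Our starting point is Posva's treatment of wild base change [Pos26]. A "stubborn" vertical divisor $E$ never becomes tame in the Frobenius tower, but its discrepancies satisfy
$$a(E^{(n)})=p^n(a(E)-\gamma)+\gamma,$$
where $\gamma$ is the wild coefficient of [BP26]. The normalized discrepancies thus converge to a quantity defined by relative differentials. Posva uses this limit to control other wild extensions.

We apply this idea to all divisors and all finite extensions at once. Normalized log discrepancies define the weight norms of Mustață–Nicaise [MN15]. These increase under base change and are bounded by Temkin's Kähler seminorm [Tem16]. The new point is that *their limit is attained at a finite level*. We prove this using Alexeev's boundedness theorem, an ultrapower and the maximum modulus principle (§§2–4). In §5 we resolve the resulting model.

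Until the last paragraph of §5, $k$ is algebraically closed.

## 2. Norms on pluricanonical forms

In §§2–4, $(X,\Delta)$ is as in Theorem B. After extending $K$, fix a log resolution $Y\to X$ that remains a log resolution over $\bar K$.

Let $\mathbb K\supset K$ be an algebraically closed field with a real absolute value extending that of $K$. Call an extension of this absolute value to $\mathbb K(X)$ *divisorial* if the residue extension has transcendence degree two. Let $\mathcal V$ be the set of divisorial absolute values of $\bar K(X)$.

For $x\in\mathcal V$ and $L/K$ finite, the valuation ring $O$ of $x$ in $L(X)$ is the local ring of a vertical prime divisor on a normal $O_L$-scheme of finite type [Kol13, 2.22]. All vertical divisors arise this way. Choose a uniformizer $\varpi$ of $O$ and a generator $\omega_0$ of $\omega_{O/O_L}$. Put
$$\eta=(\pi_L/\varpi)\,\omega_0 .$$
For a rational $q$-canonical form $s$ on $X_{\bar K}$, define
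$$|s|_{L,x}=|s/\eta^q|_x,\qquad \|s\|_L=\sup_{x\in\mathcal V}|s|_{L,x}.$$
We regard sections of $q(K_X+\Delta)$ as rational $q$-canonical forms.

Let $\mathcal X$ be a model over $O_L$ with reduced special fibre $S$. Suppose $D=K_{\mathcal X}+\Delta_{\mathcal X}+S-\mathcal X_k$ is $\mathbb Q$-Cartier, where $S=(\mathcal X_k)_{\rm red}$. If $\sigma$ generates $\mathcal O(qD)$ at the centre of $x$, then
$$|\sigma|_{L,x}=|\varpi|_x^{\,qa},\tag{1}$$
where $a$ is the log discrepancy of the corresponding divisor with respect to $(\mathcal X,\Delta_{\mathcal X}+S)$.

**Lemma 2.1.**

(a) *If $L'/L$ is finite and normal, then $|s|_{L,x}\le |s|_{L',x}$.*

(b) *For $z_1,z_2\in\bar K(X)^\times$, we have $|d\log z_1\wedge d\log z_2|_{L,x}\le1$.*

(c) *For $s\in H^0(X,q(K_X+\Delta))$, we have $\sup_L\|s\|_L<\infty$.*

*Proof.* (a) Put $e=[L':L]$ and $\pi'=\pi_{L'}$. The ring $O_1=O\otimes_{O_L}O_{L'}$ has $O$-basis $1,\pi',\dots,\pi'^{e-1}$, and $\omega_0$ generates its dualizing module over $O_{L'}$. Let $O'$ be its normalization and $\mathfrak c\subset O_1$ the conductor. Finite duality gives $\omega_{O'/O_{L'}}=\mathfrak c\,\omega_0$.

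Since $\pi'^{e-1}\notin\varpi O_1$, we have $\pi'^{e-1}\notin\varpi\mathfrak c$. So at some maximal ideal of $O'$,
$$\operatorname{ord}(\varpi\mathfrak c)\ge \operatorname{ord}(\pi'^{e-1})+1 .$$
This holds at every maximal ideal, because $\operatorname{Aut}(L'/L)$ permutes them transitively. If $\eta'$ is the generator attached to $(L',x)$, then
$$\operatorname{ord}(\eta'/\eta)=\operatorname{ord}(\varpi\mathfrak c)-\operatorname{ord}(\pi'^{e-1})-1\ge0.$$

(b) By (a), we may assume $z_i\in L(X)$. Lift a separating transcendence basis of the residue field of $O$ to $y_1,y_2\in O$. The map $O_L[y_1,y_2,T]\to O$, $T\mapsto\varpi$, is unramified. Hence $O=P/(\pi_L-uT^m)$, with $P$ local and essentially étale over $O_L[y_1,y_2,T]$, and $u\in P^\times$. By adjunction, we may choose $\eta$ so that
$$d\log(uT^m)\wedge\eta=d\log T\wedge dy_1\wedge dy_2 .$$
Lift $z_i$ to $u_iT^{a_i}$ with $u_i\in P^\times$. Then $d\log(uT^m)\wedge d\log(u_1T^{a_1})\wedge d\log(u_2T^{a_2})$ is a $P$-multiple of the right side. Thus $d\log z_1\wedge d\log z_2\in O\eta$.

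(c) By log canonicity, $s$ has logarithmic poles along a simple normal crossing divisor on $Y$. So locally on $Y$ we can write $s=g\,(d\log z_1\wedge d\log z_2)^q$ with $g$ regular. Choose finitely many such opens covering $Y$, of the form $\{h_j\neq0\}$ for sections $h_j$ of one ample line bundle. The corresponding function $g_j$ is integral over $K[h_i/h_j]_i$.

Given $x$, choose $j$ with $|h_i/h_j|_x\le1$ for all $i$. A fixed integral equation bounds $|g_j|_x$ independently of $x$. Now apply (b). ∎

## 3. Log canonical models have bounded complexity

**Proposition 3.1.** *For every finite $L/K$ there is a model $\mathcal X_L$ such that, with $S=(\mathcal X_{L,k})_{\rm red}$, the pair $(\mathcal X_L,\Delta_{\mathcal X_L}+S)$ is log canonical and*
$$D_L=K_{\mathcal X_L}+\Delta_{\mathcal X_L}+S-\mathcal X_{L,k}$$
*is ample.*

*Proof.* Take a projective log resolution of any model [CP19, BMP+]. As boundary take the sum of the strict transform of $\Delta$, the horizontal exceptional divisors and the reduced special fibre.

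The MMP for a $\mathbb Q$-factorial dlt threefold over an excellent DVR runs and terminates, in every characteristic, when the reduced boundary contains the support of the special fibre ([TY23, Theorem 6.2]; see also [HW22]). We obtain a dlt pair $(\mathcal Y,\Gamma)$ with $K_{\mathcal Y}+\Gamma$ nef. On the generic fibre this divisor is semiample, with ample model $X_L$.

Let $S'$ be the $S_2$-ification of $(\mathcal Y_k)_{\rm red}$. By Grothendieck's connectedness theorem [SGA2, XIII.2.1], the punctured formal neighbourhood in $\mathcal Y_k$ of each closed point is connected. Hence $S'\to\mathcal Y_k$ is a finite universal homeomorphism.

By adjunction, $(K_{\mathcal Y}+\Gamma)|_{S'}$ is the log canonical divisor of a semi-log canonical surface pair. It is nef, hence semiample [Tan16]. Semiampleness descends to $\mathcal Y_k$ by [Kee99, Lemma 1.4]. Finally, a line bundle on $\mathcal Y$ that is semiample on both fibres is semiample ([CT20, Theorem 1.1], [Wit21, Theorem 1.2]). Let $\mathcal X_L$ be the ample model. ∎

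Let $\Sigma_L\subset\mathcal V$ consist of the absolute values lying over components of $\mathcal X_{L,k}$.

**Lemma 3.2.** *For $s\in H^0(X_{\bar K},q(K_X+\Delta))$, we have $\|s\|_L=\max_{x\in\Sigma_L}|s|_{L,x}$.*

*Proof.* After taking a power and scaling, we may assume that $qD_L$ is Cartier and that the maximum is $1$. Let $s$ be defined over $L'\supset L$. On the normalization of $\mathcal X_L\otimes O_{L'}$, it is a section of the pullback of $\mathcal O(qD_L)$ with no poles in codimension one. So it is regular. Formula (1) and log canonicity give $|s|_{L,x}\le 1$ for all $x$. ∎

**Proposition 3.3.** *There are integers $d,q$, with $q(K_X+\Delta)$ Cartier, such that the following hold for every $L$.*

(a) *The set $\Sigma_L$ has at most $d$ elements.*

(b) *For each $x\in\Sigma_L$ there are $f_0,f_1,f_2\in H^0(X_L,q(K_X+\Delta))$ with $\|f_j\|_L=|f_j|_{L,x}=1$, such that the residues of $f_1/f_0$ and $f_2/f_0$ at $x$ are algebraically independent over $k$.*

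*Proof.* Write $\mathcal X_{L,k}=\sum m_iS_i$, and let $T_i$ be the normalization of $S_i$. Adjunction gives $D_L|_{T_i}\sim_{\mathbb Q}K_{T_i}+B_i$. The pair $(T_i,B_i)$ is log canonical, with coefficients in a set that depends only on $\Delta$ and satisfies the descending chain condition (DCC) [Kol13, 3.45, 4.9]. Moreover,
$$(K_X+\Delta)^2=\sum m_i(K_{T_i}+B_i)^2 .$$

We use Alexeev's theorems ([Ale94], [HK19, Theorems 1 and 2]). The volumes of such pairs form a DCC set, and for each fixed volume a fixed multiple of $K_{T_i}+B_i$ is very ample. By the displayed equation, $\sum m_i$ is bounded, and the volumes that occur also satisfy the ascending chain condition. So only finitely many volumes occur.

Hence there is $r$, independent of $L$, such that $r(K_X+\Delta)$ is Cartier and every $H_i=r(K_{T_i}+B_i)$ is very ample. Put
$$d_i=H_i^2\ge1,\qquad d=r^2(K_X+\Delta)^2=\sum m_id_i .$$
On any normalized base change of $\mathcal X_L$, each vertical component is finite over some $S_i$. It therefore has degree at least $1$ with respect to $rD_L$. This proves (a).

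For (b), let $W_m=H^0(X_L,mr(K_X+\Delta))$. Choose $c_0\geq 0$, independent of $L$, such that $\dim W_m\ge dm^2/2-c_0m$ for all $m\ge1$. For $0\ne s\in W_m$, define $v_i(s)\in\frac1{m_i}\mathbb Z$ by $|s|_{L,x}=|\pi_L|^{v_i(s)}$, where $x$ lies over $S_i$. Put
$$\Lambda^c=\{s:\ v_j(s)\ge c\text{ for all }j\},\qquad G_{i,c}=\Lambda^c/\{s\in\Lambda^c: v_i(s)>c\}.$$
Then $\Lambda^0$ is a lattice in $W_m$, and $\Lambda^1=\pi_L\Lambda^0$. The graded piece of this filtration in degree $c$ embeds in $\bigoplus_iG_{i,c}$. Therefore
$$\dim W_m\le\sum_i\ \sum_{c\in[0,1)\cap\frac1{m_i}\mathbb Z}\dim_kG_{i,c}.\tag{2}$$

Suppose $s_0$ represents a nonzero element of $G_{i,c}$. Taking the residue of $s/s_0$ embeds $G_{i,c}$ in $k(T_i)$. For $N$ sufficiently divisible and $s\in\Lambda^c$, the section $s^N/\pi_L^{Nc}$ of $\mathcal O(NmrD_L)$ is regular. It follows that
$$G_{i,c}\subset H^0(T_i,\lfloor F\rfloor),\qquad F=\tfrac1N\operatorname{div}\big((s_0^N/\pi_L^{Nc})|_{T_i}\big)\equiv mH_i .$$
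Let $C\in|H_i|$ be general. It is a smooth irreducible curve in the smooth locus of $T_i$. Restricting $\lfloor F\rfloor-jC$ to $C$ for $j=0,\dots,m$ gives
$$\dim G_{i,c}\le\sum_{j=0}^m(jd_i+1)\le d_i(m^2/2+3m).$$
Apply this to every term of (2) except $G_{i,0}$. We get
$$\dim G_{i,0}\ge d_im^2/2-(c_0+3d)m .\tag{3}$$

Suppose the rational map defined by $G_{i,0}$ has image of dimension at most one. Then a general $C$ dominates the image. Restriction to $C$ is then injective on $G_{i,0}$, so $\dim G_{i,0}\le md_i+1$. This contradicts (3) once $m>2c_0+6d+4$. Fix such an $m$ and put $q=mr$. ∎

## 4. The norms stabilize

Fix $d,q$ as above, and put $W=H^0(X,q(K_X+\Delta))$ and $N=\dim W$. "For large $L$" means for all finite normal extensions of $K$ containing some fixed one. Let $X^\circ$ be the smooth locus of $X$ minus the support of $\Delta$.

A *chart* over a flat $R$-algebra $R'$ consists of:

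- a finite disjoint union $U$ of smooth affine $R'$-schemes of relative dimension two;
- for each of them, an open immersion of its generic fibre into $X^\circ_{R'[1/\pi]}$;
- a generator $\theta$ of $\Omega^2_{U/R'}$.

For a valued extension $\mathbb K/K$, an $R$-morphism $u:\operatorname{Spec}O_{\mathbb K}\to U$ defines a $K$-linear map
$$\ell_u:W\to\mathbb K,\qquad \ell_u(s)=(s/\theta^q)(u).$$
We extend it linearly. If $u$ is an $O_L$-point with $L/K$ finite, then
$$|\ell_u(s)|\le\|s\|_L\qquad\text{for all }s\in W_{\bar K}.\tag{4}$$
To see this, pull the chart back to $O_L$. The component of the special fibre through $u$ defines an $x\in\mathcal V$, for which we may take $\eta=\theta$. If $|s/\theta^q|_x\le1$, then $s/\theta^q$ has no pole near $u$ over a field of definition of $s$. This gives (4).

**Lemma 4.1.** *Let $\mathbb K$ be algebraically closed and let $x$ be divisorial on $\mathbb K(X)$. There is a chart $(U,\theta)$ over $O_{\mathbb K}$ such that:*

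(a) *the valuation ring $O_x$ is the local ring of $U$ at a generic point of its special fibre;*

(b) *$\theta=d\log z_1\wedge d\log z_2$ with $z_1,z_2\in K(X)\otimes_K\mathbb K$;*

(c) *for each $s\in W_{\mathbb K}$ there is a section $u$ of $U$ with $|\ell_u(s)|=|s/\theta^q|_x$.*

*Proof.* The value group of $x$ is $|\mathbb K^\times|$, and its residue extension is finitely generated. Lift a separating transcendence basis to $z_1,z_2$. Then $x$ restricts to the Gauss norm on $\mathbb K(z_1,z_2)$, which is defectless by the stability theorem [Kuh10, Theorem 1.1]. Hence $x$ is unramified over it, and $O_x$ is essentially étale over the Gauss valuation ring [Ray70, Ch. X]. Spreading out gives a smooth $U$ satisfying (a), on which $d\log z_1\wedge d\log z_2$ generates $\Omega^2$.

Every nonzero rational function is a constant times a unit of $O_x$. So we can shrink $U$ until its generic fibre is open in $X^\circ_{\mathbb K}$. For the same reason, all logarithmic differentials are regular at $O_x$. Write each $z_i$ as a quotient of elements of $K(X)\otimes\mathbb K$ and expand $d\log z_1\wedge d\log z_2$. One of the four terms is a generator at $O_x$, which gives (b) after shrinking.

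For (c), scale $s/\theta^q$ to be a unit of $O_x$. Choose a closed point of the special fibre where it is a unit, and lift that point by Hensel's lemma. ∎

**Proposition 4.2.** *There is a basis $e_1,\dots,e_N$ of $W_{\bar K}$ such that $\|\sum c_je_j\|_L=\max|c_j|$ for all large $L$ and all $c_j\in\bar K$.*

*Proof.* Apply Lemma 4.1 to any element of $\mathcal V$. The resulting functionals span the dual of $W_{\bar K}$. The chart and finitely many of its sections descend to a finite extension. By (4), the unit balls of $\|\cdot\|_L$ therefore have uniformly bounded coordinates for large $L$.

*Step 1: limits of the divisors.* Choose an ultrafilter on the directed set of these $L$ containing every set $\{L:L\supset L_0\}$. All limits below are taken along it. Let $\mathcal B$ be the ring of bounded families $(c_L)$ in $\bar K$, and let $\mathbb K$ be its quotient by the ideal of families with $\lim|c_L|=0$. This is a valued field containing $\bar K$. It is algebraically closed, because monic polynomials of fixed degree with bounded coefficients have bounded roots.

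Write $\Sigma_L=\{x_{L,1},\dots,x_{L,d}\}$, allowing repetitions. Let $A=\bigoplus_mH^0(X,mq(K_X+\Delta))$. For $s\in A_m\otimes_K\mathbb K$, represented by $(s_L)\in A_m\otimes_K\mathcal B$, put
$$|s|_i=\lim|s_L|_{L,x_{L,i}} .$$
By Lemma 2.1(c), this is finite and independent of the representative. It is multiplicative, and ultrametric in each degree. So the homogeneous elements with $|s|_i=0$ span a prime ideal $\mathfrak p_i\subset A_{\mathbb K}$.

The sections that Proposition 3.3(b) provides for $x_{L,i}$ have bounded coordinates. They define $f_0,f_1,f_2\in W_{\mathbb K}$. For every homogeneous polynomial $\Phi$ over $\mathbb K$, the number $|\Phi(f_0,f_1,f_2)|_i$ is the largest absolute value of a coefficient of $\Phi$, since the same holds at each level $L$. Thus the $f_j$ are algebraically independent modulo $\mathfrak p_i$.

As $A_{\mathbb K}$ is a finitely generated domain of dimension three, $\mathfrak p_i=0$. Hence $|s/s'|_{x_i}=|s|_i/|s'|_i$ defines an absolute value $x_i$ on $\mathbb K(X)$. It extends the Gauss norm on $\mathbb K(f_1/f_0,f_2/f_0)$, so it is divisorial.

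If $(h_L)\in K(X)\otimes_K\mathcal B$ has image $h\in\mathbb K(X)$, then
$$|h|_{x_i}=\lim|h_L|_{x_{L,i}}.\tag{5}$$
This follows by writing $h_L=s_L/b$ with a fixed homogeneous denominator $b\in A$.

*Step 2: comparison with charts.* Let $(U_i,\theta_i)$ be the chart that Lemma 4.1 provides for $x_i$. We claim that
$$|s|_i\le|s/\theta_i^q|_{x_i}\qquad(s\in W_{\mathbb K}).\tag{6}$$
The ratio of the two sides does not depend on $s\ne0$, so we may take $0\neq s\in W$.

Choose a separating transcendence basis $t_1,t_2$ of $K(X)/K$, and write $s=g\,(dt_1\wedge dt_2)^q$. Write $\theta_i=d\log z_1\wedge d\log z_2$, and lift $z_j$ to $(z_{j,L})\in K(X)\otimes\mathcal B$. The Jacobians $J_L=\det(\partial z_{j,L}/\partial t_l)$ form an element of $K(X)\otimes\mathcal B$ lifting $J=\det(\partial z_j/\partial t_l)\neq0$. By Lemma 2.1(b), for almost all $L$,
$$|s|_{L,x_{L,i}}\le\big|g\,(z_{1,L}z_{2,L}/J_L)^q\big|_{x_{L,i}} .$$
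Taking limits with (5) gives (6).

The chart $\coprod U_i$ descends to a chart $U$ over a finitely generated $R$-subalgebra of $O_{\mathbb K}$. In particular, $U$ is an affine $R$-scheme of finite type. Let $U(O_{\mathbb K})$ denote its set of points as an $R$-scheme. Lemmas 2.1(a), 3.2 and 4.1(c), together with (6), give
$$\|s\|_L\le\lim_{L'}\|s\|_{L'}=\max_i|s|_i\le\sup_{u\in U(O_{\mathbb K})}|\ell_u(s)|\qquad(s\in W_{\bar K}).\tag{7}$$

*Step 3: return to a finite extension.* Fix a $K$-basis $b_1,\dots,b_N$ of $W$. On the $N$-fold product $U^N$ over $R$, consider
$$\delta(u_1,\dots,u_N)=\det(\ell_{u_j}(b_l))\in\mathcal O(U^N)[1/\pi].$$
Every $O_{\mathbb K}$-point of $U^N$ gives a bounded multiplicative seminorm on the affinoid $K$-algebra $\widehat{\mathcal O(U^N)}[1/\pi]$. So the value of $|\delta|$ at such a point is at most the spectral seminorm of $\delta$. By the maximum modulus principle [BGR, §6.2], the spectral seminorm is attained at a maximal ideal.

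Thus there are a finite extension $L_0/K$ and points $u_1,\dots,u_N\in U(O_{L_0})$ that maximize $|\delta|$ on all of $U(O_{\mathbb K})^N$. The maximum is nonzero by Lemma 4.1(c).

By Cramer's rule, every $\ell_u$ with $u\in U(O_{\mathbb K})$ is an $O_{\mathbb K}$-linear combination of the $\ell_{u_j}$. So for large $L\supset L_0$, inequalities (4) and (7) give
$$\max_j|\ell_{u_j}(s)|\le\|s\|_L\le\max_j|\ell_{u_j}(s)| .$$
Take the basis dual to the $\ell_{u_j}$. ∎

**Proof of Theorem B.** Let $L$ be large and $x\in\Sigma_L$. The sections $f_j$ of Proposition 3.3(b) are $O_{\bar K}$-linear combinations of $e_1,\dots,e_N$. Hence $|e_a|_{L,x}=1$ for some $a$, and two of the ratios, say $e_b/e_a$ and $e_c/e_a$, have algebraically independent residues. So $x$ extends the Gauss norm on $\bar K(e_b/e_a,e_c/e_a)$.

There are finitely many triples $(a,b,c)$, and each of these Gauss norms has finitely many extensions to $\bar K(X)$. Therefore one finite set $\Sigma\subset\mathcal V$ contains $\Sigma_L$ for all large $L$.

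For each $x\in\Sigma$, the chart $(U_x,\theta_x)$ of Lemma 4.1 descends to $O_L$ for large $L$. The divisor that $x$ defines over such an $L$ has multiplicity one. Thus $\mathcal X_{L,k}$ is reduced, and $\mathcal X_L$ is the required model.

It remains to treat base change. For large $L$, in every degree $q'$, Lemma 3.2 gives $\|s\|_L=\max_{x\in\Sigma}|s/\theta_x^{q'}|_x$. This does not depend on $L$. Let $L'/L$ be finite. The scheme $\mathcal X_L\otimes O_{L'}$ is normal, because its generic fibre is normal and its special fibre is reduced. For divisible $q'$, the sheaf $\mathcal O(q'D_L)$ is generated by global sections $\sigma$. If $L''$ is the normal closure of $L'/K$, then
$$\|\sigma\|_{L'}\le\|\sigma\|_{L''}=\|\sigma\|_L\le1 .$$
By (1), all vertical divisors have nonnegative log discrepancy after base change. The horizontal ones do by hypothesis. ∎

**Proof of Corollary C.** The stack is separated and of finite type [BMP+, Corollary 10.2]. It suffices to check the existence part of the valuative criterion for complete DVRs with algebraically closed residue field, allowing finite extensions. Residue characteristic zero is classical.

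In residue characteristic $p>5$, the criterion is proved in [ABP24, Theorem 1.1] under the hypothesis of locally stable reduction. That hypothesis serves to produce, after a finite extension, a stable model for each component of the normalization of the generic fibre, with the conductor as boundary. Theorem B supplies these models. The remaining steps are Posva's gluing theorems [Pos24] and the $S_2$ property of the special fibre [ABP24], and both are unconditional. The same deduction is used in [Chu24] for large $p$. ∎

## 5. Semistable reduction

Now let $p>5$ and let $X$ be smooth. We freely replace $K$ by finite extensions.

### 5.1. Good models

A closed point of a model is *toric* if its completed local ring is
$$R[[\tau^\vee\cap\mathbb Z^3]]/(\chi^\rho-\pi),$$
where $\tau$ is a three-dimensional simplicial cone whose primitive generators have *heights* (values of $\rho$) equal to $(1,1,1)$ or $(1,1,0)$.

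A closed point is *special* if its completed local ring is $(R[[x,y,z]]/(f))^{\mu_n}$ with $f$ as in the table.

| Type | $f$ | Conditions |
|---|---|---|
| $A_{e-1}$ | $xy+P(z)$ | $\deg P=e\ge2$ |
| $D_{e+1}$ | $x^2+y^2z+cy+P(z)$ | $\deg P=e\ge3$ |
| $E_6$ | $x^2+y^3+Q(z)y+P(z)$ | $\deg P=4,\ \deg Q\le2$ |
| $E_7$ | $x^2+y^3+P(z)y+Q(z)$ | $\deg P=3,\ \deg Q\le4$ |
| $E_8$ | $x^2+y^3+Q(z)y+P(z)$ | $\deg P=5,\ \deg Q\le3$ |
| $T_e$ | $xy+P(z^n)$ | $\deg P=e\ge1,\ P(0)\ne0$ |

The polynomial $P$ is monic. Its other coefficients, the coefficients of $Q$, and $c$ lie in $\pi R$. In the $E$ types, the subleading coefficient of $P$ is zero. We have $n=1$ except in type $T$. There $n>1$, and $\mu_n$ acts with weights $(a,-a,1)$, where $0<a<n$ and $\gcd(a,n)=1$.

Every point at which the special fibre has a rational double point is special. Indeed, for $p>5$ these singularities have their classical equations [Art77], and the first five rows are versal deformations of them.

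Call a model of $X$ *good* if:

- its special fibre is reduced;
- every closed point is smooth over $R$, toric or special;
- at every closed point, the formal branches of the special fibre lie on distinct components.

Goodness and the types of special points are preserved by finite base change.

### 5.2. Existence of a good model

Choose a smooth curve $H\subset X$ with $K_X+\frac12H$ ample. Apply Theorem B to $(X,\frac12H)$, and take a $\mathbb Q$-factorial dlt modification $\mathcal Y$ of the resulting pair [BMP+, Corollary 9.21]. Its generic fibre is still $X$.

Put $S=(\mathcal Y_k)_{\rm red}$ and $D=K_{\mathcal Y}+S-\mathcal Y_k$. The pair $(\mathcal Y,S)$ is dlt. Its log canonical centres are the components, double curves and triple points of $S$. Dropping the horizontal boundary only increases discrepancies. So (1) and the last assertion of Theorem B give
$$|\sigma|_{L,x}\le1\tag{8}$$
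for every finite $L/K$, every $x\in\mathcal V$, and every generator $\sigma$ of a Cartier multiple of $D$ at the centre of $x$.

**Lemma 5.1.** *Let $O$ be the valuation ring of a log canonical place of $(\mathcal Y,S)$, with residue field $\kappa$ and $\pi=u\varpi^m$. Then $\kappa[w]/(w^m-\bar u)$ is reduced. The ring $O_1=O[w]/(w^m-u)$ is essentially smooth over $R[\pi^{1/m}]$, where $\pi^{1/m}=w\varpi$, and $\eta$ generates its canonical module.*

*Proof.* Put $L=K(\pi^{1/m})$. The conductor of $O\otimes O_L=O[w\varpi]\subset O_1$ is $\varpi^{m-1}O_1$. So $\eta$ generates $\omega_{O_1/O_L}$.

At a maximal ideal of the normalization of $O_1$, let $\varpi'$ be a uniformizer and let $c$ generate the conductor of that normalization over $O_1$. For $x$ above this ideal,
$$|\eta|_{L,x}=|\varpi'/(c\,\pi^{1/m})|_x\ge1 .$$
At a log canonical place, $\sigma$ is a unit times a power of $\eta$. So (8) forces equality. Thus $c$ is a unit and $\pi^{1/m}$ is a uniformizer, at every maximal ideal. The assertions follow, as $k$ is perfect. ∎

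Let $M$ be the least common multiple of the multiplicities of $\mathcal Y_k$. Let $\mathcal Z$ be the normalization of $\mathcal Y\otimes R[\pi^{1/M}]$, and let $Z$ be its special fibre. By Lemma 5.1, $Z$ is reduced, $K_{\mathcal Z}$ is the pullback of $D$, and
$$\mathcal O_{\mathcal Z}=\bigoplus_{j=0}^{M-1}\mathcal O_{\mathcal Y}\big(\lfloor j\mathcal Y_k/M\rfloor\big)\,\pi^{j/M}.\tag{9}$$
(Both sides of (9) are reflexive, and they agree in codimension one.)

By (8), $(\mathcal Z,Z)$ is log canonical, so $\mathcal Z$ is klt. On a klt threefold with perfect residue fields of characteristic $p>5$, every $\mathbb Q$-Cartier divisorial sheaf is Cohen–Macaulay [BK, Theorems 3 and 17]. In particular, all $\omega_{\mathcal Z}^{[j]}$ are Cohen–Macaulay. The surface $Z$ is $S_2$, and it has at worst nodes in codimension one [Kol13, 2.31].

We must check that the wild part of this base change creates no new log canonical centres on the fibre.

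**Lemma 5.2.** *Let $T'\to T$ be a finite universal homeomorphism of normal henselian surface germs over $k$. Let $C'$ be a reduced, possibly zero, divisor with image $C$. If $(T,C)$ is plt and $(T',C')$ is log canonical, then $(T',C')$ is plt.*

*Proof.* Suppose not. We use the classification of log canonical surface pairs [Kol13, §3.3]. After a cyclic cover of degree dividing $12$, étale off the closed point, either $C'$ has two branches, or $T'$ is simple elliptic or a cusp. By topological invariance of the étale site, this cover comes from a tame cover of $T$, which is again plt. Replace both germs by these covers.

The boundary of a plt germ has at most one branch, which excludes the first case. In the other cases, the exceptional curve $E'$ of a resolution of $T'$ has $H^1(E',\mathbb Z/\ell)\ne0$ for $\ell\neq p$. A Frobenius twist of $T$ maps to $T'$ by a universal homeomorphism. A suitable resolution of this twist maps, with connected fibres, onto the resolution of $T'$. So $H^1(E',\mathbb Z/\ell)$ injects into the $H^1$ of its exceptional curve. But $T$ is a rational singularity, so that curve is a tree of rational curves. This is a contradiction. ∎

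**Lemma 5.3.** *The nodal curves of $Z$ lie over double curves of $S$. The normalization of $Z$, with its conductor, is plt at all points not lying over triple points of $S$.*

*Proof.* Write $M=M_0p^b$ with $p\nmid M_0$. Let $\mathcal Y^t$ be the normalized base change to $R[\pi^{1/M_0}]$, with reduced special fibre $S^t$. This cover is tame. So $(\mathcal Y^t,S^t)$ is log canonical, and its log canonical centres lie over those of $(\mathcal Y,S)$ [Kol13, 2.42–2.43].

By (9), the $p^b$-th power of a section of $\mathcal O_Z$ comes from $\mathcal Y^t$. Hence $Z\to S^t$ is a universal homeomorphism.

A nodal curve of $Z$ has two geometric branches. Its image is therefore a singular curve of $S^t$, and so a log canonical centre. This proves the first claim.

Let $\xi\in S^t$ be a closed point that is not a log canonical centre. Near $\xi$, the pair stays log canonical after adding a small multiple of a Cartier divisor through $\xi$ that contains no log canonical centre. By adjunction, the normalization of $S^t$ with its different is plt above $\xi$. The second claim now follows from Lemma 5.2. ∎

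**Proposition 5.4.** *The model $\mathcal Z$ is good.*

*Proof.* First consider a triple point of $S$. There $\mathcal Y$ is regular and $\pi=u\,t_1^{m_1}t_2^{m_2}t_3^{m_3}$. If $p$ divided every $m_i$, the exceptional divisor of the blow-up of this point would contradict Lemma 5.1. So some $m_i$ is prime to $p$, and we can absorb $u$ into $t_i$ in the completion. The normalized base change is then toric. Its heights are $(1,1,1)$ because $Z$ is reduced. Its three branches lie over distinct components of $S$.

Let $\xi\in\mathcal Z$ be any other closed point, and rename the base ring $R$. We adapt the local analysis of [KSB88] and [Kaw99, §3]. Let $n$ be the index of $K_{\mathcal Z}$ at $\xi$. Let $\tilde A=\bigoplus_{j=0}^{n-1}\omega_{\mathcal Z}^{[j]}$ be the completed index-one cover, for a general trivialization of $\omega_{\mathcal Z}^{[n]}$. It is a local $\mathbb Z/n$-graded ring, and it is a $\mu_n$-torsor off the closed point. Since its summands are Cohen–Macaulay, $\tilde A/\pi$ is the index-one cover of $Z$.

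*The special fibre of the cover.* If $Z$ is normal at $\xi$, it is klt there by Lemma 5.3. Then $\tilde A/\pi$ is regular or a rational double point [Kaw99, Theorem 1].

Otherwise $\xi$ lies over a double curve in $S_1\cap S_2$, for two components $S_1,S_2$ of $S$. Each normalized branch of $Z$ is plt, so it carries exactly one smooth conductor branch. Since $Z$ is $S_2$, it is formally connected in codimension one, and so has at most two branches. By going-down it has exactly two, lying over $S_1$ and $S_2$.

Let $n_1,n_2$ be the indices of the two plt pairs. Their differents on the double curve have coefficients $1-1/n_1$ and $1-1/n_2$. These agree because $K_Z$ is $\mathbb Q$-Cartier. Sections of $\omega_Z^{[j]}$ are pairs of sections on the two branches with matching residues [Kol13, 5.8], so $n=n_1=n_2$. The index-one cover of each plt pair is smooth with smooth boundary [Kaw99, Theorem 1]. (Changing the trivialization does not change embedding dimensions.) The same description of sections now gives $\tilde A/\pi\cong k[[x,y,z]]/(xy)$.

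*The equation.* If $n=1$ and $Z$ is normal at $\xi$, then $\xi$ is smooth or special.

Suppose $n>1$. The torsor property excludes a $\mu_n$-fixed section over $R$, so $\tilde A$ is not formally smooth over $R$. Write $\tilde A=R[[x,y,z]]/(f)$ with $x,y,z,f$ homogeneous. Again there is no fixed section, so $f(0)\ne0$ and $\deg f=0$. If a prime divisor of $n$ divided $\deg x$, the positive-dimensional locus $y=z=0$ would have nontrivial stabilizers. So all three degrees are units modulo $n$.

The quadratic part of $f$ modulo $\pi$ is nonzero. If $n>2$, it contains no squares, so we may assume it contains $xy$. If $n=2$, then $f$ has no cubic terms. The quadratic part then has rank at least two, since $x^2+(\text{order}\ge4)$ is neither a rational double point nor a normal crossing.

So whenever $n>1$ or $Z$ is non-normal at $\xi$, the graded splitting lemma gives $f=xy+h(z^n)$. For $n>1$ we can normalize the weights to $(a,-a,1)$. If $Z$ is normal at $\xi$, Weierstrass preparation gives type $T$.

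If $Z$ is non-normal, we may write $h=\pi^bP$ with $b>0$ and $P$ a Weierstrass polynomial. The pullback of a Cartier multiple of $S_1$ is a principal divisor supported on one branch, say $\{\pi=x=0\}$. If $\deg P>0$, this divisor meets the two-dimensional locus $\{y=P(z^n)=0\}$ only at the closed point. That contradicts Krull's principal ideal theorem. Hence $P=1$, and $\xi$ is toric with heights $(1,1,0)$. ∎

### 5.3. Removing special points

Well-order the types by
$$A_1<A_2<\dots<D_4<D_5<\dots<E_6<E_7<E_8<T_1<T_2<\cdots.$$

**Proposition 5.5.** *Let $\xi$ be a special point of a good model. After a finite extension, there is a blow-up supported at $\xi$ that is a good model, and whose special points above $\xi$ have strictly smaller type.*

*Proof.* In type $A$, extend $K$ and translate $z$ so that $P(0)=0$.

Write $\mathbf x=(x,y,z)$ and $f=\sum c_\alpha\mathbf x^\alpha$. Choose positive integer weights $w$ for which the reduction $f_0$ of $f$ is homogeneous, say of weight $\nu$. In type $T$, take $w=(a,ne-a,1)$. Every monomial of $f$ not occurring in $f_0$ has weight less than $\nu$. At least one such monomial occurs, because $X$ is smooth. After extending $K$, choose a power $\lambda$ of the uniformizer with
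$$|\lambda|=\max_{w(\alpha)<\nu}|c_\alpha|^{1/(\nu-w(\alpha))}<1 .$$

Blow up $(\mathbf x,\lambda)$ with weights $(w,1)$. Explicitly, put
$$F(\mathbf t,u)=\sum c_\alpha(u/\lambda)^{\nu-w(\alpha)}\mathbf t^\alpha,\qquad \mathcal A=R[t_1,t_2,t_3,u,v]/(uv-\lambda,\ F),$$
with $\mathbf x=(v^{w_i}t_i)_i$. Grade $\mathcal A$ by $\mathbb Z\oplus\mathbb Z/n$, with
$$\deg t_i=(w_i,w_i),\qquad \deg u=(1,0),\qquad \deg v=(-1,0).$$
The blow-up is $\operatorname{Proj}\bigoplus_{j\ge0}\mathcal A_{(j,0)}$. It is the blow-up of an ideal primary to the maximal ideal. Such an ideal descends from the completion, so we obtain a projective modification of the model with the same generic fibre. We examine its closed points above $\xi$.

*Points with $u=0$.* Here $v=0$ as well. The point corresponds to a $\mathbb G_m$-orbit in the smooth surface $\{f_0(\mathbf t)=0\}\setminus\{0\}$. The orbit has coordinate ring $k[\epsilon^{\pm1}]$ for a Laurent monomial $\epsilon$ in $\mathbf t$. In an invariant affine neighbourhood in that surface, it is cut out by one homogeneous element $\zeta$. After this localization, the graded map
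$$R[u,v,\zeta,\epsilon^{\pm1}]/(uv-\lambda)\longrightarrow\mathcal A$$
is étale along the orbit, and is an isomorphism modulo $(\pi,u,v,\zeta)$. So it is an isomorphism modulo every power of that ideal.

Take degree-zero parts. The completed local ring of the blow-up is the ring of invariants of $R[[u,v,\zeta]]/(uv-\lambda)$ under a finite diagonalizable group acting diagonally. This point is toric with heights $(1,1,0)$. One of its two branches is exceptional and the other is not.

*Points with $u\ne0$.* This chart is $\{F(\mathbf t,1)=0\}/\mu_n$. Rename its coordinates $x,y,z$. The reduction $g$ of $F(\mathbf t,1)$ has the same shape as $f$, with coefficients $\bar P,\bar Q,\bar c$ over $k$. By the choice of $\lambda$, we have $g\neq f_0$.

- **Type $A$.** We have $\bar P(0)=0$ and $\bar P\ne z^e$. So every root of $\bar P$ has multiplicity less than $e$, and the type drops.

- **Type $T$.** If the origin lies on $g=0$, it has type $T_{e'}$ with $e'=\operatorname{ord}_0\bar P<e$. Where $z\ne0$, the quotient has equation $x'y'+\bar P(z')=0$, with $x'=xz^{-a}$, $y'=yz^a$ and $z'=z^n$. Its singularities have type $A$. Where $x\ne0$ or $y\neq0$, the quotient is smooth.

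In the remaining types, $g=x^2+h(y,z)$. The polynomial $h$ is reduced, because its top-weight part is. Double points of $h$ give type $A$. Triple points with at least two distinct tangents give type $D$.

- **Type $D$.** A triple point of $h=y^2z+\bar cy+\bar P(z)$ must be the origin, and then $\bar c=0$. Since $g\neq f_0$, we have $\operatorname{ord}_0\bar P<e$, and the type drops.

- **Type $E$.** Write $h=y^3+\alpha(z)y+\beta(z)$. A triple point with a single tangent has the form $(0,z_0)$, with $\operatorname{ord}_{z_0}\alpha\ge3$ and $\operatorname{ord}_{z_0}\beta\ge4$. It has type $E_6$ if $\operatorname{ord}\beta=4$. It has type $E_7$ if $\operatorname{ord}\alpha=3$ and $\operatorname{ord}\beta\ge5$. In each of the three rows, the degree bounds show that the type drops unless $\bar Q=0$ and $\bar P=(z-z_0)^{\deg P}$. In that case $z_0=0$, because the subleading coefficient vanishes and $p>5$. This would give $g=f_0$, which is excluded. ∎

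A good model has finitely many special points. Proposition 5.5 replaces one of them by finitely many of smaller type. By well-foundedness of the multiset order, finitely many steps give a good model without special points.

### 5.4. Toric resolution

We finish by subdividing cones, as in [KKMS]. We use only rays generated at height one, so the special fibre stays reduced and the model stays good. Its components are $\mathbb Q$-Cartier, because the cones are simplicial.

Each triple point determines a lattice triangle at height one. Each double curve $C\subset S_1\cap S_2$ determines an edge. Its lattice length $b$ is the Cartier index of $S_1$ at the generic point of $C$.

If $b>1$, take the normalized blow-up of the ideal
$$\mathcal O(-rS_1)+\mathcal O(-r(b-1)S_2)$$
near $C$, with $r$ sufficiently divisible. At every point of $C$, this is the star subdivision at the lattice point of the edge adjacent to the vertex $S_1$. If a triangle has an interior lattice point, make the star subdivision there. This is a blow-up supported at a closed point. Each operation lowers the finite number of lattice points in edges and triangles that are not vertices.

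When none is left, the model is regular at triple points and at generic points of double curves. Finitely many singular points remain. Their cones have heights $(1,1,0)$ and regular proper faces.

A non-regular simplicial cone with primitive generators $v_i$ of heights $(1,1,0)$ or $(1,1,1)$ contains a nonzero lattice point $\sum c_iv_i$ with $0\le c_i<1$. In the first case, this point has height one. In the second case, its height is one or two. If it is two, then all $c_i>0$, and we use $\sum(1-c_i)v_i$ instead.

Star subdivision at such a point lowers multiplicities and leaves regular faces unchanged. Repeating this resolves each remaining singular point by a projective toric modification supported at that point. The modification is the blow-up of an ideal primary to the maximal ideal, so it descends from the completion.

The resulting model is projective and regular. Its special fibre is reduced with normal crossings, and its branches at each point lie on distinct components. This proves Theorem A for algebraically closed $k$.

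Finally, let $k$ be perfect. Apply the result over the completed maximal unramified extension of $K$. The valuation ring obtained is the completion of $O_L^{\rm sh}$ for some finite $L/K$. Indeed, Krasner's lemma handles the separable part, and the purely inseparable part is generated by a root of a uniformizer. Spread out the flat projective model, with the identification of its generic fibre, over a finitely generated $O_L^{\rm sh}$-subalgebra. Greenberg's approximation theorem [Gre66] gives a specialization over $O_L^{\rm sh}$ that agrees with the given model modulo $\pi_L^2$. It is regular and has the same special fibre, and it descends to a finite unramified extension of $L$. This proves Theorem A. ∎

**Proof of Corollary D.** The conclusion holds for K3 surfaces with potentially semistable reduction, by [Mat15] and [LM18]; see [TY23, §1] for this formulation. Apply Theorem A. ∎
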